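# Positive harmonic functions on groups of intermediate growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lyons and Sullivan conjectured in 1984 that a normal cover of a closed manifold carries a non-constant positive harmonic function if and only if its deck group has exponential growth. We disprove this. On an uncountable family of Grigorchuk groups of intermediate growth, the Green function decays exponentially along a cyclic subgroup. This holds for every finitely supported irreducible random walk and every cocompact Riemannian cover. Barlow's Harnack chain argument then gives non-constant positive harmonic functions. Our main estimate also shows that the return probability on the first Grigorchuk group is $\exp(-\Theta(\sqrt n))$.

## 1. Introduction

### Previous results

Groups of polynomial growth have no non-constant positive harmonic functions, either for symmetric finitely supported random walks [Ma, HS] or for normal covers of closed manifolds [LS]. Lyons and Sullivan [LS, p. 305] conjectured that such functions exist on a cover exactly when the deck group has exponential growth.

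The "if" direction is known. After work of Bougerol and Élie [BoE] on linear groups, it was proved by Amir and Kozma [AK] for random walks and by Polymerakis [Po] for covers. Intermediate growth was left open: see [Po, §1], [AK] and [To, Question 8.5]. To my knowledge, the answer was not known for any group of intermediate growth. The bounded harmonic functions that Erschler [Er] constructed on such groups require heavy-tailed measures.

For the first Grigorchuk group $\mathfrak G$, the best bounds I know on the return probability are
$$e^{-Cn^{1/2}}\le \mu^{*2n}(e)\le e^{-cn^{1/3}}.$$
The lower bound follows from entropy estimates [Ka, AAMV]. The upper bound follows from the exponential lower bound on the Følner function [EZ, Example 1.3].

### New results

Let $A=\{e,a\}$ and $B=(\mathbb Z/2)^2$. Let $\omega=(\omega_0,\omega_1,\dots)$ be a sequence of epimorphisms $B\to A$, and let $\sigma$ be the shift. The Grigorchuk group $G_\omega=\langle A,B\rangle$ acts on the right on the rooted binary tree. The element $a$ exchanges the two subtrees of the root. An element $t\in B$ acts on these subtrees as $(\omega_0(t),t)$, with entries read in $G_{\sigma\omega}$.

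Let $\Omega_r$ be the set of sequences in which no $r+1$ consecutive terms are equal. For $\omega\in\Omega_r$, the group $G_\omega$ has intermediate growth [Gr]. Cycling through all three epimorphisms gives $\mathfrak G$.

Write $g(x,y)=\sum_{n\ge0}\mu^{*n}(x^{-1}y)$ for the Green function.

**Theorem 1.** *Let $\omega\in\Omega_r$, and suppose that one of the three epimorphisms occurs only finitely often in $\omega$. Let $G=G_\omega$.*

*(a) There is $z\in G$ with the following property. For every finitely supported probability measure $\mu$ whose support generates $G$ as a semigroup, there are $C,\theta_0>0$ with $g(z^n,e)\le Ce^{-\theta_0|n|}$. There are non-constant positive $\mu$-harmonic functions. In fact, for every $|\theta|<\theta_0$ there is a positive $\mu$-harmonic $h$ with $h(zx)=e^\theta h(x)$.*

*(b) Every connected normal Riemannian cover of a closed manifold with deck group $G$ carries a non-constant positive harmonic function.*

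The group $G$ has three generators, so it is the deck group of a cover of the closed surface of genus three. Hence **the Lyons–Sullivan conjecture is false**.

**Theorem 2.** *Let $\omega\in\Omega_r$; this includes the first Grigorchuk group. For every symmetric, finitely supported, generating probability measure $\mu$ on $G_\omega$,*
$$c\sqrt n\le-\log\mu^{*2n}(e)\le H(\mu^{*n})\le C\sqrt n\qquad(n\ge1),$$
*where $H$ is Shannon entropy.*

The first inequality is the new one. A short independent lamplighter argument also gives a torsion example.

**Theorem 3.** *There is a torsion group of intermediate growth on which every symmetric, finitely supported, generating probability measure has a non-constant positive harmonic function.*

We do not decide whether $\mathfrak G$ itself has a non-constant positive harmonic function, which is the specific question asked in [AK].

### Method

Barlow [Ba, Theorem 1] multiplies Harnack inequalities along a path to bound a hitting probability from below. He then sums over a sphere to bound the volume. The proofs in [AK, Po] follow the same pattern, and the summation is why they need exponential growth. We keep the chain, and contradict it along a single path.

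For this we need an upper bound on the Green function along that path. We obtain it by Agmon's method [Ag] from a new Hardy inequality, proved by recursion on the tree. The recursion uses walks induced on finite-index subgroups, as in [BV, Ka]. It also uses the fact that the augmentation ideal is controlled by the Laplacian when the abelianization is finite (compare [NT]).

### Notation

Functions are real-valued and are identified with multiplication operators. Put $\rho_yu(x)=u(xy)$. For a finite subgroup $F$, let $\pi_F=|F|^{-1}\sum_{y\in F}\rho_y$, an orthogonal projection. On any $G_\omega$ set
$$p=\pi_A,\qquad q=\pi_B,\qquad \Delta=2-p-q,\qquad \mathcal E(u)=\langle\Delta u,u\rangle.$$
Then $0\le\Delta\le2$. If $y$ is a product of $n$ elements of $A\cup B$, then
$$\|u-\rho_yu\|\le2n\,\mathcal E(u)^{1/2}.\tag{1}$$

## 2. From a Hardy inequality to Theorem 1

Sections 3–5 prove the following.

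**Theorem 4.** *For $G$ as in Theorem 1, there are $z\in G$ and $f:G\to\mathbb R$ with $qf=f$ and $f(z^n)=n$ for all $n\in\mathbb Z$, such that $M=\rho_af-f$ satisfies $|M|\le1$ and*
$$\|Mu\|^2\le C\,\mathcal E(u)\qquad(u\in\ell^2(G)).$$

We record two consequences. Since $M\not\equiv0$ and $\mathcal E$ is left invariant,
$$\sup_xu(x)^2\le C\mathcal E(u).\tag{2}$$
Since $pM=0$, we also have
$$\Big|\sum Mu^2\Big|=\Big|\sum M\big(u^2-(pu)^2\big)\Big|\le2\|Mu\|\mathcal E(u)^{1/2}+\mathcal E(u)\le C\mathcal E(u).$$
Each $\nabla_yf:=\rho_yf-f$ is a finite sum of right translates of $M$. By (1), a fixed right translation changes $\mathcal E$ by a bounded factor. Hence $\nabla_yf$ is bounded, and
$$\sum(\nabla_yf)^2u^2+\Big|\sum(\nabla_yf)u^2\Big|\le C_y\,\mathcal E(u).\tag{3}$$

**Proof of Theorem 1(a).** Let $P=\sum\mu(y)\rho_y$ and
$$P_\theta=e^{\theta f}Pe^{-\theta f}=\sum_y\mu(y)e^{-\theta\nabla_yf}\rho_y.$$
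We have $\langle(1-P)u,u\rangle=\frac12\sum\mu(y)\|u-\rho_yu\|^2\ge c\,\mathcal E(u)$. For $|\theta|\le1$, write $\rho_yu=u+(\rho_yu-u)$ and $e^{-\theta\nabla_yf}-1=-\theta\nabla_yf+O(\theta^2(\nabla_yf)^2)$. Then (1) and (3) give
$$|\langle(P_\theta-P)u,u\rangle|\le C|\theta|\,\mathcal E(u).$$
So there is $\theta_0>0$ with $\langle(1-P_\theta)u,u\rangle\ge\frac c2\mathcal E(u)$ for $\theta=\pm\theta_0$.

Let $g_O$ be the Green function of the walk killed on leaving a finite set $O\ni e$. For $u=e^{\theta f}g_O(\cdot,e)$, (2) gives
$$\tfrac c2\mathcal E(u)\le\langle(1-P_\theta)u,u\rangle=u(e)\le C\mathcal E(u)^{1/2}.$$
Thus $\mathcal E(u)$, and hence $\sup u$, is bounded independently of $O$. Exhausting $G$, we get
$$g(x,e)\le Ce^{-\theta_0|f(x)|}.\tag{4}$$

Now apply Barlow's chain to $v=g(\cdot,e)$. The function $h_n(x)=v(z^nx)/v(z^n)$ is positive and is harmonic except at $z^{-n}$. By the local Harnack inequality, the sequence $(h_n)$ is precompact for pointwise convergence. Its limit points are positive harmonic functions equal to $1$ at $e$. If they were all constant, then $h_n(z)\to1$, and
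$$v(z^n)=v(e)\prod_{k<n}h_k(z)=e^{-o(n)}.\tag{5}$$
This contradicts (4).

For the last assertion, irreducibility gives $g(\cdot,y)\le C_y\,g(\cdot,e)$. Also $|f(z^nx)-n|\le C_x$. So for $|\theta|<\theta_0$ the series
$$h^y(x)=\sum_{n\in\mathbb Z}e^{-\theta n}g(z^nx,y)$$
converges. It is superharmonic, is harmonic off $\langle z\rangle y$, and satisfies $h^y(zx)=e^\theta h^y(x)$. Let $y$ run through infinitely many distinct cosets, and take a limit point of $h^y/h^y(e)$. ∎

**Proof of Theorem 1(b).** Let $\mathcal M$ be the cover. Choose $0\le\chi\in C_c^\infty(\mathcal M)$ with $\sum_{x\in G}\chi(x^{-1}\cdot)=1$, and put $F=\sum_xf(x)\chi(x^{-1}\cdot)$. Choose a smooth, connected, relatively compact domain $U\supset\operatorname{supp}\chi$ such that the finite set $Y=\{y:yU\cap U\ne\emptyset\}$ contains $A\cup B$.

For $u\in C_c^\infty(\mathcal M)$, let $\bar u(x)$ be the mean of $u$ on $xU$. The Poincaré inequality on $U$ gives
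$$\mathcal E(\bar u)+\sum_x\int_{xU}(u-\bar u(x))^2\le C\int|\nabla u|^2.$$
On $xU$ we have $|F-f(x)|\le C$ and $|\nabla F|\le C\sum_{y\in Y}|\nabla_yf(x)|$. So (2) and (3) imply
$$\int|\nabla F|^2u^2+\sup_x\int_{xU}u^2\le C\int|\nabla u|^2.\tag{6}$$

Let $v_O$ solve $-\operatorname{div}\nabla v_O=\chi$ with zero boundary values on a smooth relatively compact domain $O\supset U$. For $u=e^{\theta F}v_O$, integration by parts gives
$$\int|\nabla u|^2-\theta^2\int|\nabla F|^2u^2=\int\chi e^{\theta F}u.$$
For small $\theta>0$, (6) bounds $\int|\nabla u|^2$ independently of $O$. It follows that $\int_{z^nU}v_O^2\le Ce^{-2\theta n}$.

As $O$ exhausts $\mathcal M$, the functions $v_O$ increase to a positive function $v$, harmonic off $\operatorname{supp}\chi$. Fix $o\in U$. The local Harnack inequality gives $v(z^no)\le Ce^{-\theta n}$ for large $n$. The chain (5), applied to $v(z^n\cdot)/v(z^no)$, now produces a non-constant positive harmonic function. ∎

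## 3. The first-level stabilizer

In Sections 3–6, constants $C$ depend only on $r$ unless stated otherwise. Fix $\omega\in\Omega_r$, and put $G=G_\omega$ and $\Gamma=G_{\sigma\omega}$. The first-level stabilizer $\Lambda$ has index two in $G$. It is the subgroup of $\Gamma^2=\Gamma\times\Gamma$ generated by
$$B_0=aBa=\{(t,\omega_0(t)):t\in B\},\qquad B_1=B=\{(\omega_0(t),t):t\in B\}.$$

Let $j\le r$ be the least index with $\omega_j\ne\omega_0$. Let $d$ generate $\ker\omega_0$, and let $b$ generate $\ker\omega_j$. Inside $\Gamma$ define
$$D=\langle a,b\rangle,\qquad \Sigma=\{xdx^{-1}:x\in D\},\qquad N=\langle\Sigma\rangle.$$

**Lemma 5.** *The group $D$ is dihedral of order $m=2^{j+2}$, and $\Gamma=N\rtimes D$. If $\iota$ is the automorphism of $D$ exchanging $a$ and $b$, then*
$$\Lambda=N^2\rtimes\{(x,\iota x):x\in D\}.$$
*For $s\in\Sigma$, both $(s,e)$ and $(e,s)$ are products of at most $m+1$ elements of $B_0\cup B_1$.*

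**Proof.** We first recall that for $\omega'\in\Omega_r$ there is a homomorphism $\beta:G_{\omega'}\to B$ that kills $a$ and fixes $B$. Indeed, take a reduced word with $n$ letters from $B$ that represents the identity. Its two section words represent the identity, share these letters between them, and have at most $\lceil n/2\rceil$ of them each. By induction on $n$, the product of the letters is trivial. The case $n\le1$ holds because $B$ acts faithfully.

In $G_{\sigma^i\omega}$ we have $(ab)^2=(ba,ab)$ for $i<j$, and $(ab)^2=(b,b)$ for $i=j$. So in $\Gamma$ the element $(ab)^{2^j}$ fixes level $j$, with all sections there equal to $b$. It is therefore the central involution of $D$, and $|D|=2^{j+2}$.

Both $D$ and $d$ normalize $N$, so $N$ is normal and $\Gamma=ND$. The element $d\in\Gamma$ fixes level $j$, with sections in $\{e,a,d\}$. Thus all level-$j$ sections of elements of $N$ lie in $\beta^{-1}\{e,d\}$, and so $(ab)^{2^j}\notin N$. Every non-trivial normal subgroup of $D$ contains its central involution. Hence $N\cap D=\{e\}$.

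The remaining claims follow because $\Lambda$ is generated by $(d,e),(e,d),(a,b),(b,a)$. ∎

## 4. Comparison with the product walk

Give $\Gamma^2$ the measure **$2/m$ times counting measure**. Every other group, including $\Lambda$ and $N^2$, carries counting measure. On $\ell^2(\Gamma^2)$ let
$$\Delta_0=\Delta\otimes1,\qquad\Delta_1=1\otimes\Delta,\qquad S=\Delta_0+\Delta_1.$$

**Proposition 6.** *There is a bounded linear map $J:\ell^2(G)\to\ell^2(\Gamma^2)$, commuting with left translation by $N^2$, such that $\psi=J\phi$ satisfies*
$$\tfrac14\langle S\psi,\psi\rangle\le\mathcal E(\phi)+C\|\Delta\phi\|^2,\tag{7}$$
$$\|S\psi\|+\|\psi-p\phi\|_{\ell^2(\Lambda)}\le C\|\Delta\phi\|,\tag{8}$$
$$\big|\,\|\psi\|-\|\phi\|\,\big|\le C\mathcal E(\phi)^{1/2}.\tag{9}$$

The exact coefficient of $\mathcal E(\phi)$ in (7) is what allows us to iterate.

**Proof.** *Step 1: restriction to $\Lambda$.* Put $v=(p\phi)|_\Lambda$ and $T=2-\pi_{B_0}-\pi_{B_1}$. For $x\in\Lambda$,
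$$qp\phi(x)=\pi_{B_1}v(x),\qquad qp\phi(xa)=\pi_{B_0}v(x).\tag{10}$$
Thus $Tv=2\,p(1-q)p\phi|_\Lambda$. Since $p(1-q)p=p\Delta(2-\Delta)$, we obtain
$$\langle Tv,v\rangle=\|(1-q)p\phi\|^2\le2\mathcal E(\phi),\qquad\|Tv\|\le4\|\Delta\phi\|.\tag{11}$$

*Step 2: induced walks.* Consider the walk on $\Lambda$ with transition operator $1-T/2$. Each of its coordinates is the walk on $\Gamma$ with transition operator $1-\Delta/2$. By Lemma 5, one coordinate lies in $N$ exactly when the other does.

Hitting and return times of $N^2$ are those of a walk on the finite group $D$, so they have uniform exponential tails. Let $|y|$ denote word length in $N$ with respect to $\Sigma$. A product of $n$ elements of $A\cup B$ has the form $yx$ with $x\in D$ and $|y|\le n$. Hence the return law to $N^2$, and the hitting laws from the points $(x,\iota x)$, have uniformly bounded fourth moments.

Let $\nu$ be the return law, and let $\bar\nu$ be its common marginal. Define
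$$\hat T=2\sum_{y\in N^2}\nu(y)(1-\rho_y),\qquad L=2\sum_{y\in N}\bar\nu(y)(1-\rho_y),\qquad \hat S=L\otimes1+1\otimes L.$$
Let $E:\ell^2(N)\to\ell^2(\Gamma)$ and $E_\Lambda:\ell^2(N^2)\to\ell^2(\Lambda)$ be the harmonic extensions given by the hitting laws. Their kernels have row sums $1$ and, by left invariance, column sums $m$. So their norms are at most $\sqrt m$.

The function $\Delta E\eta$ equals $L\eta$ on $N$ and vanishes elsewhere. Likewise, $TE_\Lambda\eta$ is $\hat T\eta$ extended by zero. In particular, $L=E^*\Delta E$ and $\hat T=E_\Lambda^*TE_\Lambda$.

Now let $\eta=v|_{N^2}$. We claim that
$$\langle\hat T\eta,\eta\rangle\le\langle Tv,v\rangle,\qquad \|\hat T\eta\|+\|v-E_\Lambda\eta\|\le C\|Tv\|.\tag{12}$$
The first inequality is the Dirichlet principle. For the second, taking adjoints gives $\hat T\eta=E_\Lambda^*Tv$. Also $v'=v-E_\Lambda\eta$ vanishes on $N^2$, and every point of $\Lambda$ is within $m$ steps of $N^2$. Hence $\|v'\|^2\le C\langle Tv',v'\rangle=C\langle Tv,v'\rangle$, which proves (12).

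*Step 3: measures with zero marginals.* Applying (1) to $E\xi$ gives $\|(1-\rho_y)\xi\|\le C|y|\,\|L^{1/2}\xi\|$ for $y\in N$. In particular $L$ is injective, since $N$ is infinite. The elements $s\in\Sigma$ are involutions, so
$$1-\rho_s=\tfrac12(1-\rho_s)^2,\qquad 1-\rho_{ys}=(1-\rho_y)+(1-\rho_s)-(1-\rho_y)(1-\rho_s).$$
Induction on $|y|$ gives
$$|\langle(1-\rho_y)\xi,\xi'\rangle|\le C|y|^2\,\|L^{1/2}\xi\|\,\|L^{1/2}\xi'\|.$$
Thus $1-\rho_y=L^{1/2}Y_yL^{1/2}$ with $\|Y_y\|\le C|y|^2$.

Let $\kappa$ be a finite signed measure on $N^2$ with both marginals zero and $\sum|\kappa(y_0,y_1)|\,|y_0|^2|y_1|^2\le C$. Then
$$\rho(\kappa):=\sum_y\kappa(y)\rho_y=\sum\kappa(y_0,y_1)(1-\rho_{y_0})\otimes(1-\rho_{y_1})=\hat SY\hat S,\quad\|Y\|\le C.\tag{13}$$
The last step uses that $L^{1/2}\otimes L^{1/2}$ is $\hat S$ times a contraction commuting with $\hat S$.

Take $\kappa=2(\nu+\delta_e\otimes\delta_e-\bar\nu\otimes\delta_e-\delta_e\otimes\bar\nu)$. This gives
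$$\hat S-\hat T=\hat SY\hat S,\qquad\|Y\|\le C.\tag{14}$$
We also have $\hat S\le C\hat T$. Indeed, the moment bound on $\bar\nu$ and the last claim of Lemma 5 give
$$\langle\hat S\xi,\xi\rangle\le C\sum_{s\in\Sigma}\big(\|\xi-\rho_{(s,e)}\xi\|^2+\|\xi-\rho_{(e,s)}\xi\|^2\big)\le C\langle TE_\Lambda\xi,E_\Lambda\xi\rangle.$$

Put $U=1-\hat S^{1/2}Y\hat S^{1/2}$, so that $\hat T=\hat S^{1/2}U\hat S^{1/2}$. Since $\hat S^{1/2}$ has dense range, $U$ is self-adjoint and $U\ge1/C$. Multiplying out shows that
$$\hat S=\hat T+\hat S^{1/2}U^{-1}\hat S^{1/2}Y\hat T.$$
Together with (11) and (12), this gives
$$\|\hat S\eta\|\le C\|\hat T\eta\|\le C\|\Delta\phi\|.\tag{15}$$

*Step 4: the map.* Define $\psi=J\phi=(E\otimes E)\eta$. Using $E^*E\le m$, the weight $2/m$, and (14),
$$\langle S\psi,\psi\rangle\le2\langle\hat S\eta,\eta\rangle\le2\langle\hat T\eta,\eta\rangle+C\|\hat S\eta\|^2.$$
Now (11), (12) and (15) give (7).

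The formula for $\Delta E$ gives $\|S\psi\|\le C\|\hat S\eta\|$. For $x\in D$ and $n\in N^2$,
$$(\psi-E_\Lambda\eta)\big(n(x,\iota x)\big)=\rho(\kappa_x)\eta(n).$$
Here $\kappa_x$ is the product of the marginals of the hitting law from $(x,\iota x)$, minus that law. By (13), $\|\psi-E_\Lambda\eta\|_{\ell^2(\Lambda)}\le C\|\hat S\eta\|$. With (11), (12) and (15), this proves (8).

Finally, $N^2$ has index $2m$ in $G$ and index $m^2$ in $\Gamma^2$. Compare the restrictions of $\phi$ and $\psi$ to each coset with $\eta$, using (1) and (7). Both $\|\phi\|$ and $\|\psi\|$ are within $C\mathcal E(\phi)^{1/2}$ of $\sqrt{2m}\,\|\eta\|$. This proves (9). ∎

## 5. The Hardy inequality

Call a function $f$ on a Grigorchuk group *admissible* if $qf=f$ and $M=\rho_af-f$ satisfies $|M|\le1$ and $qM=0$. We always have $\rho_aM=-M$.

Given admissible $f_0,f_1$ on $\Gamma$, define $f=f_0\oplus f_1$ on $G$ by
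$$f(x)=pf_0(x_0)+f_1(x_1),\qquad f(xa)=f_0(x_0)+pf_1(x_1)\qquad\big(x=(x_0,x_1)\in\Lambda\big).$$
The first expression is $B_1$-invariant and the second is $B_0$-invariant, so $qf=f$. Moreover,
$$M(x)=-M(xa)=\tfrac12\big(M_1(x_1)-M_0(x_0)\big).\tag{16}$$
Since $pM_i=qM_i=0$, the function $f$ is admissible.

The factor $\frac12$ in (16) matches the factor $\frac14$ in (7). To absorb the errors, we strengthen the Hardy inequality by a quartic term and allow a concave correction. Put $\Phi(x)=x/(1+x)$. For $0<w\le1\le K$ and $0\le\lambda\le2$, consider the condition
$$\sum(M^2+wM^4)(qu)^2\le\big\langle(K\Delta+\Phi(K\Delta)+\lambda)u,u\big\rangle\quad\text{for all }u\in\ell^2.\tag{$H_\lambda$}$$
Every admissible function satisfies $(H_2)$.

**Proposition 7.** *There are $w,K$, depending only on $r$, such that if admissible $f_0,f_1$ satisfy $(H_\lambda)$, then $f_0\oplus f_1$ satisfies $(H_{3\lambda/4})$.*

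### Two estimates on $\Gamma$

Constants $C$ below do not depend on $w,K,\lambda$. Let $Q$ denote either $q$ or $pq$. By (1), $\mathcal E(Qu)\le C\mathcal E(u)$. Since $p$ commutes with $|M|$, we have $Q^*WQ\le qWq$ whenever $W$ is a non-negative function of $|M|$. In particular, $(H_\lambda)$ implies
$$Q^*(M^2+wM^4)Q\le2K\Delta+\lambda.\tag{17}$$
Call a function on $\Gamma$ *periodic* if it factors through $\Gamma/N$.

**Lemma 8.** *Let $\xi$ be periodic with $|\xi|\le1$.*

*(a) If $\xi$ has mean zero, then $Q^*\xi Q=\zeta\Delta+\Delta\zeta+X$, where $\zeta$ is a function with $|\zeta|\le C$, and $\pm X\le C\Delta$.*

*(b) If $f$ is admissible on $\Gamma$ and satisfies $(H_\lambda)$, then $\pm Q^*\xi MQ\le CK^{-1/2}(K\Delta+\lambda)$.*

**Proof.** (a) Solve $\Delta\zeta=Q^*\xi$ on the finite group $\Gamma/N$. The operator $X=Q^*\xi Q-\zeta\Delta-\Delta\zeta$ has a symmetric kernel with bounded entries, bounded range and zero row sums. Hence
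$$\langle Xu,u\rangle=-\tfrac12\sum_{x,x'}X(x,x')(u(x)-u(x'))^2,$$
and (1) applies.

(b) Let $F_1=A$, $F_2=B$ and $F_3=\langle ab\rangle$. Each $\pi_{F_i}$ annihilates $M$. For $F_3$ this holds because $M=\rho_{ab}f-f$.

Suppose a function on $\Gamma/N$ is orthogonal to all $F_1$-invariant and all $F_2$-invariant functions. Then it changes sign under both $\rho_a$ and $\rho_b$, so it is $F_3$-invariant. We can therefore write $\xi=\xi_1+\xi_2+\xi_3$, with $\xi_i$ invariant under $F_i$ and $|\xi_i|\le C$.

Let $v=Qu$ and $\bar v=\pi_{F_i}v$. Then $\sum\xi_iM\bar v^2=0$. Since $v^2-\bar v^2=2v(v-\bar v)-(v-\bar v)^2$,
$$\Big|\sum\xi_iMv^2\Big|\le C\|Mv\|\mathcal E(u)^{1/2}+C\mathcal E(u)\le CK^{-1/2}\|Mv\|^2+CK^{1/2}\mathcal E(u).$$
Now use (17). ∎

We will also use the following fact for self-adjoint operators:
$$\pm X\le Y,\quad\pm X'\le Y'\quad\Longrightarrow\quad\pm X\otimes X'\le Y\otimes Y'.\tag{18}$$
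It follows by adding suitable pairs of the positive operators $(Y\pm X)\otimes(Y'\pm X')$.

### Proof of Proposition 7

We will choose a large number $\alpha$, then $w$, then $K$. Constants $C$ depend on none of these. Constants $C_*$ may depend on $\alpha$ and $w$, but not on $K$ or $\lambda$.

Given $u\in\ell^2(G)$, put $\phi=(1+\alpha\Delta)^{-1}u$ and $\psi=J\phi$. Then
$$\mathcal E(u)\ge\mathcal E(\phi)+2\alpha\|\Delta\phi\|^2,\qquad\|u\|^2\ge\|\phi\|^2+2\alpha\mathcal E(\phi).$$
For $\alpha$ large, (7) and (9) therefore give
$$\tfrac14\langle S\psi,\psi\rangle\le\mathcal E(u)-\alpha\|\Delta\phi\|^2,\qquad \|\psi\|^2\le\tfrac65\|u\|^2-\alpha\mathcal E(\phi).\tag{19}$$
Put $\Theta=KS/4$ and $\mathcal R=K\|\Delta\phi\|^2+\lambda\mathcal E(\phi)$. By (7) and (8),
$$K\|S\psi\|^2+\lambda\langle S\psi,\psi\rangle\le C\mathcal R.\tag{20}$$
Let $I$ be the left side of the inequality to be proved.

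*Step 1: transfer to $\Gamma^2$.* Put $\Psi_0=(q\otimes pq)\psi$ and $\Psi_1=(pq\otimes q)\psi$. We claim that
$$\|qu-\Psi_1\|_{\ell^2(\Lambda)}+\|\rho_aqu-\Psi_0\|_{\ell^2(\Lambda)}\le C_*\|\Delta\phi\|.\tag{21}$$
We have $qu=qp\phi+(1+\alpha)q\Delta\phi$. By (10) and (8), $qu$ is therefore within $C_*\|\Delta\phi\|$ of $\pi_{B_1}\psi$ in $\ell^2(\Lambda)$. Next,
$$\pi_{B_1}=p\otimes q+(1-p)\otimes q',$$
where $q'\le1-q$ is the projection associated with the sign character of $B$ with kernel $\ker\omega_0$. The second summand is a projection bounded by $\Delta_0\Delta_1\le S^2$. Also $p-pq=p\Delta$. Thus $\|\pi_{B_1}\psi-\Psi_1\|\le2\|S\psi\|$. The argument for $\Psi_0$ is symmetric, and (21) follows.

For real $y,\varepsilon$ and $|M|\le1$,
$$(M^2+wM^4)(y+\varepsilon)^2\le(M^2+2wM^4)y^2+6\varepsilon^2/w.$$
Also $(x-y)^4\le\frac32(x^4+y^4)+22x^2y^2$. Put $V_i=M_i^2+\frac34wM_i^4$, a function of coordinate $i$. Then (16) and (21) give
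$$I\le\sum_{k=0,1}\sum_\Lambda\Big[\tfrac14(V_0+V_1)-\tfrac12M_0M_1+3wM_0^2M_1^2\Big]\Psi_k^2+C_*\|\Delta\phi\|^2.\tag{22}$$

In the next three steps, $\Psi=(Q_0\otimes Q_1)\psi$ denotes either $\Psi_0$ or $\Psi_1$. With $\xi_x=\mathbf 1_{Nx}-1/m$, Lemma 5 gives
$$\mathbf 1_\Lambda=\sum_{x\in D}\mathbf 1_{Nx}\otimes\mathbf 1_{N\iota x}=\frac1m+\sum_{x\in D}\xi_x\otimes\xi_{\iota x}.\tag{23}$$

*Step 2: the terms $V_i$.* The constant $1/m$ in (23) contributes at most $\frac12\langle(qV_0q\otimes1)\psi,\psi\rangle$ to $\sum_\Lambda V_0\Psi^2$.

For the other terms, let $W=Q_0^*\xi_xV_0Q_0$. Then $\pm W\le2K\Delta+\lambda$ by (17), and $\|Wv\|\le2\|M_0^2qv\|$. Apply Lemma 8(a) in the second coordinate, followed by (18) and (20):
$$\big|\langle(W\otimes Q_1^*\xi_{\iota x}Q_1)\psi,\psi\rangle\big|\le C\|(M_0^2q\otimes1)\psi\|\,\|S\psi\|+C\mathcal R.$$
By Young's inequality, these terms contribute in total at most
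$$\tfrac w8\|(M_0^2q\otimes1)\psi\|^2+C\mathcal R+C_*\|\Delta\phi\|^2.$$
Hence
$$\sum_\Lambda V_0\Psi^2\le\tfrac12\big\langle\big(q(M_0^2+wM_0^4)q\otimes1\big)\psi,\psi\big\rangle+C\mathcal R+C_*\|\Delta\phi\|^2.$$
The same holds for $V_1$. Apply $(H_\lambda)$ in each coordinate, and use the concavity inequality $\Phi(K\Delta_0)+\Phi(K\Delta_1)\le2\Phi(2\Theta)$. The terms $V_i$ in (22) contribute at most
$$\Big\langle\Big(\Theta+\frac{\Theta}{1+2\Theta}+\frac\lambda2\Big)\psi,\psi\Big\rangle+C\mathcal R+C_*\|\Delta\phi\|^2.$$

*Step 3: the term $M_0M_1$.* By the first equality in (23), Lemma 8(b) and (18),
$$\Big|\sum_\Lambda M_0M_1\Psi^2\Big|\le\frac CK\big\langle(K\Delta_0+\lambda)(K\Delta_1+\lambda)\psi,\psi\big\rangle\le C\mathcal R+\frac{C\lambda}K\|\psi\|^2.$$

*Step 4: the term $M_0^2M_1^2$.* The operator $X=Q_0^*M_0^2Q_0\otimes Q_1^*M_1^2Q_1$ satisfies $0\le X\le1$. By (17), it also satisfies
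$$X\le(2K\Delta_0+\lambda)(2K\Delta_1+\lambda)\le32\Theta^2+4\lambda.$$
Split $\psi$ into its spectral parts for $\Theta\le1$ and $\Theta>1$. Use the last bound on the first part, and $X\le1$ on the second. The triangle inequality for $\|X^{1/2}\cdot\|$ gives
$$\sum_\Lambda M_0^2M_1^2\Psi^2\le C\big\langle(\min(\Theta,1)^2+\lambda)\psi,\psi\big\rangle.$$

*Step 5: choice of constants.* We have shown that, for some $C_1=C_1(r)$,
$$I\le\Big\langle\Big(\Theta+\frac\Theta{1+2\Theta}+C_1w\min(\Theta,1)^2\Big)\psi,\psi\Big\rangle+\Big(\frac12+C_1w+\frac{C_1}K\Big)\lambda\|\psi\|^2+C_1\mathcal R+C_*\|\Delta\phi\|^2.$$
Choose $\alpha$ so that (19) holds and $\frac58\alpha\ge C_1+1$. Choose $w$ so that $C_1w\le\frac1{16}$ and
$$\frac x{1+2x}+C_1w\min(x,1)^2\le\frac x{1+\frac65x}\qquad(x\ge0).$$
Finally choose $K\ge\max(1,16C_1,C_*)$. The coefficient of $\lambda\|\psi\|^2$ is now at most $\frac58$, and the last two terms total at most $(C_1+1)\mathcal R$. The negative terms in (19) absorb them, leaving
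$$I\le K\mathcal E(u)+\Big\langle\frac\Theta{1+\frac65\Theta}\psi,\psi\Big\rangle+\tfrac34\lambda\|u\|^2.$$

For a positive operator $X$ and $c>0$,
$$\Big\langle\frac X{1+cX}v,v\Big\rangle=\min_{v'}\Big(\langle Xv',v'\rangle+c^{-1}\|v-v'\|^2\Big).$$
Apply this with $X=\Theta$, $c=\frac65$ and $v=\psi$, testing with $v'=J(1+\alpha\Delta)^{-1}u'$. By (19) for $u'$ and for $u-u'$,
$$\Big\langle\frac\Theta{1+\frac65\Theta}\psi,\psi\Big\rangle\le\min_{u'}\big(K\mathcal E(u')+\|u-u'\|^2\big)=\langle\Phi(K\Delta)u,u\rangle.$$
This proves $(H_{3\lambda/4})$. ∎

### Proof of Theorem 4

First suppose that one epimorphism never occurs in $\omega$. Let $t_*$ generate its kernel, so that $\omega_i(t_*)=a$ for all $i$. Put $z=at_*$. Call an admissible $f$ *straight* if $f(z^n)=n$ for all $n\in\mathbb Z$.

Straight functions exist. The orbit of the ray $o=0^\infty$ is infinite, because $G$ is transitive on each level. It does not contain $1^\infty$, because each generator changes at most one digit. On a ray beginning with $1^i0$, an element $t\in B$ flips the next digit if $\omega_i(t)=a$, and otherwise fixes the ray. So the orbit is a two-sided line whose edges alternate between $a$ and $t_*$, and each of its points is moved by exactly two elements of $B$.

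Identify this line with $\mathbb Z$ so that $o=0$ and $oa=1$. Put $f(x)=\lceil (ox)/2\rceil$. Then $qf=f$, $M(x)=(-1)^{ox}$, $qM=0$ and $f(z^n)=n$.

Now let $f'$ be straight on $\Gamma$, and put $f=(-f')\oplus f'$. Since $z^2=(z^{-1},z)$, we have $f(z^{2n})=2n-\frac12$. Since $|f(xz)-f(x)|\le1$, it follows that $f+\frac12$ is straight.

Start at $G_{\sigma^k\omega}$ and apply Proposition 7 $k$ times. This gives a straight function on $G$ satisfying $(H_\lambda)$ with $\lambda=2(3/4)^k$. These functions are uniformly Lipschitz and vanish at $e$. A pointwise limit point is straight and satisfies $(H_0)$.

For general $\omega$ as in Theorem 1, apply this to a suitable shift, and restore the deleted terms one at a time. Given $f'$ and $z'$ on $\Gamma$, take $f=0\oplus f'$ and any $z\in\Lambda$ with second coordinate $z'$. Then $f(z^n)=n$, and $(H_0)$ holds by Proposition 7.

Finally, $(H_0)$ gives
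$$\|Mu\|\le\|Mqu\|+\|u-qu\|\le(\sqrt{2K}+1)\,\mathcal E(u)^{1/2}.\qquad∎$$

## 6. Proof of Theorem 2

Let $n_\omega$ be the spectral measure of $\Delta$ on $G_\omega$ at $\delta_e$. Let $\lambda>0$ be small, and let $\phi\ne0$ lie in the range of $\mathbf 1_{[0,\lambda]}(\Delta)$. By (7) and (9), $\psi=J\phi$ is non-zero and
$$\langle S\psi,\psi\rangle\le\lambda'\|\psi\|^2,\qquad\lambda'=4\lambda(1+C_0\sqrt\lambda).$$
So $\mathbf 1_{[0,\lambda']}(S)J$ is injective on that range.

A bounded injective equivariant map cannot decrease von Neumann dimension, and restricting to a subgroup of index $k$ multiplies dimension by $k$ [Lü, §1.1]. Taking dimensions over $N^2$ gives
$$2m\;n_\omega[0,\lambda]\le m^2\,(n_{\sigma\omega}*n_{\sigma\omega})[0,\lambda'].\tag{24}$$

Put $\bar m=2^{r+2}$ and
$$Z(\tau)=\sup_{\omega\in\Omega_r}\int e^{-\tau\lambda}\,dn_\omega(\lambda).$$
The standard bound $C\tau^{-1/2}$ for heat kernels on infinite connected graphs shows that $Z(\tau)\to0$. Write the integral as $\int_0^\infty\tau e^{-\tau\lambda}n_\omega[0,\lambda]\,d\lambda$, and use (24) for $\lambda\le\tau^{-1/4}$. For large $\tau$,
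$$Z(\tau)\le e^{-\tau^{3/4}}+\frac{\bar m}2\,Z\Big(\frac\tau{4(1+C_0\tau^{-1/8})}\Big)^2.$$

Take $\tau_0$ large and set $\tau_{k+1}=4\tau_k(1+C_0\tau_k^{-1/8})$. Then $4^k\tau_0\le\tau_k\le C4^k\tau_0$. The numbers $\zeta_k=\bar mZ(\tau_k)$ satisfy $\zeta_0\le e^{-1}$ and
$$\zeta_{k+1}\le\tfrac12e^{-2^{k+1}}+\tfrac12\zeta_k^2.$$
Hence $\zeta_k\le e^{-2^k}$, and by monotonicity $Z(\tau)\le Ce^{-c\sqrt\tau}$.

The walk with transition operator $1-\Delta/2$ has return probability at most $Z(n)$ at time $2n$. By [PS], any two symmetric, finitely supported, generating measures have comparable return probabilities, up to constant factors and linear changes of time. This proves the first inequality.

The second is Jensen's inequality applied to $\mu^{*2n}(e)=\sum_x\mu^{*n}(x)^2$. The third is the binary-tree case of [AAMV, Theorem 2]. That theorem gives $H(\mu^{*n})\le C\sqrt n$ for every symmetric finitely supported measure on the principal groups of directed automorphisms of the binary tree, which contain the groups $G_\omega$. ∎

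## 7. Proof of Theorem 3

Let $X$ be the $\mathfrak G$-orbit of $1^\infty$, and let
$$W=\mathfrak G\wr_X\mathfrak G=\Big(\bigoplus_X\mathfrak G\Big)\rtimes\mathfrak G.$$
This is a finitely generated torsion group containing $\mathfrak G$. Bartholdi and Erschler [BE] showed that $H\wr_X\mathfrak G$ has subexponential growth whenever the finitely generated group $H$ does. So $W$ has intermediate growth.

We use a discrete version of the classical construction of harmonic functions from ends [LT]. The group $W$ acts transitively on $Y=\mathfrak G\times X$ by
$$(l,x)(\varphi,\gamma)=(l\varphi(x),x\gamma).$$
This action commutes with left multiplication in the first coordinate. The Schreier graph for the standard generators contains a Cayley graph of $\mathfrak G$, which is transient. By comparison of Dirichlet forms, the $\mu$-walk on $Y$ is transient.

Let $X_0\subset X$ be a non-empty finite set containing the supports of all lamp configurations that occur in $\operatorname{supp}\mu$. Put $Y_l=\{l\}\times X$ and $F_l=\{l\}\times X_0$. The walk can leave $Y_l$ only from $F_l$. By symmetry of $\mu$, it can enter $Y_l$ only at $F_l$.

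Fix $o\in Y$. Let $h$ be a limit point of $g_Y(\cdot,y_n)/g_Y(o,y_n)$, where $g_Y$ is the Green function on $Y$ and $y_n\to\infty$ within $Y_e$. Then $h$ is positive and harmonic, and
$$h(y)\le\mathbb P_y(\text{hit }F_e)\,\max_{F_e}h\qquad(y\notin Y_e).$$
Suppose $h$ is constant. Then the walk hits $F_e$ almost surely from every point outside $Y_e$. By translation, it hits $F_l$ almost surely from every point outside $Y_l$. Fixing $l\ne e$, it visits the finite sets $F_e$ and $F_l$ infinitely often, contradicting transience.

So $h$ is non-constant, and $\gamma\mapsto h(o\gamma)$ is the required function on $W$. ∎

## References

- [Ag] S. Agmon, *Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations*, Princeton, 1982.
- [AAMV] G. Amir, O. Angel, N. Matte Bon, B. Virág, The Liouville property for groups acting on rooted trees, *Ann. Inst. H. Poincaré Probab. Stat.* 52 (2016); arXiv:1307.5652.
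- [AK] G. Amir, G. Kozma, Every exponential group supports a positive harmonic function, arXiv:1711.00050.
- [Ba] M. T. Barlow, Some remarks on the elliptic Harnack inequality, *Bull. London Math. Soc.* 37 (2005).
- [BE] L. Bartholdi, A. Erschler, Growth of permutational extensions, *Invent. Math.* 189 (2012).
- [BV] L. Bartholdi, B. Virág, Amenability via random walks, *Duke Math. J.* 130 (2005).
- [BoE] P. Bougerol, L. Élie, Existence of positive harmonic functions on groups and on covering manifolds, *Ann. Inst. H. Poincaré Probab. Stat.* 31 (1995).
- [Er] A. Erschler, Boundary behavior for groups of subexponential growth, *Ann. of Math.* 160 (2004).
- [EZ] A. Erschler, T. Zheng, Isoperimetric inequalities, shapes of Følner sets and groups with Shalom's property $H_{\rm FD}$, *Ann. Inst. Fourier* 70 (2020).
- [Gr] R. I. Grigorchuk, Degrees of growth of finitely generated groups, and the theory of invariant means, *Math. USSR-Izv.* 25 (1985).
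- [HS] W. Hebisch, L. Saloff-Coste, Gaussian estimates for Markov chains and random walks on groups, *Ann. Probab.* 21 (1993).
- [Ka] V. A. Kaimanovich, "Münchhausen trick" and amenability of self-similar groups, *Internat. J. Algebra Comput.* 15 (2005).
- [LT] P. Li, L.-F. Tam, Harmonic functions and the structure of complete manifolds, *J. Differential Geom.* 35 (1992).
- [Lü] W. Lück, *$L^2$-Invariants: Theory and Applications to Geometry and K-Theory*, Springer, 2002.
- [LS] T. Lyons, D. Sullivan, Function theory, random paths and covering spaces, *J. Differential Geom.* 19 (1984).
- [Ma] G. A. Margulis, Positive harmonic functions on nilpotent groups, *Soviet Math. Dokl.* 7 (1966).
- [NT] T. Netzer, A. Thom, Real closed separation theorems and applications to group algebras, *Pacific J. Math.* 263 (2013).
- [PS] C. Pittet, L. Saloff-Coste, On the stability of the behavior of random walks on groups, *J. Geom. Anal.* 10 (2000).
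- [Po] P. Polymerakis, Positive harmonic functions on groups and covering spaces, arXiv:1906.11723.
- [To] M. Tointon, Characterisations of algebraic properties of groups in terms of harmonic functions, arXiv:1409.6326.
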